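\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbf P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Random polynomial systems]{Roots of random polynomial systems with general coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of random polynomials in several variables whose coefficients are independent but may be discrete, for instance random signs. We prove that the Kostlan--Shub--Smale formula is universal: under a moment of order $2+\eta$, a system of $d$ equations of degree $n$ in $d$ unknowns has on average $(1+O(n^{-c}))\,n^{d/2}$ real solutions, and their number concentrates. We also prove that the common complex zeros equidistribute, in every codimension and for arbitrary orthonormal bases, assuming only that the coefficients are non-degenerate and have a logarithmic moment. Both results come from one small-ball estimate, which is uniform over all subvarieties of polynomial degree.
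\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random systems and universality}
Kostlan \cite{Kos93} and Shub and Smale \cite{SS93} proved that $d$ independent Gaussian polynomials of degree $n$ in $d$ variables, with orthogonally invariant variances, have on average exactly $n^{d/2}$ common real zeros. This is the square root of the B\'ezout number. On the complex side, the common zeros of Gaussian polynomials or holomorphic sections equidistribute towards a Monge--Amp\`ere measure \cite{SZ99,DS06,BS07}. The universality problem asks whether these statements survive when the coefficients are no longer Gaussian.

\medskip
For a single equation the answer is known. The real zeros in one variable were treated by Tao and Vu \cite{TV15} under a moment of order $2+\eta$; see also \cite{FK20,NV22}, and \cite{AN26,DNO26} for recent results on fluctuations in related one-variable models. The complex zeros equidistribute for every non-degenerate law with a logarithmic moment. This is proved in \cite{IZ13,Dau21} in one variable, and extended to hypersurfaces by Bloom, Dauvergne and Levenberg \cite{BDL24}.

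\medskip
Much less is known for two or more equations. Coefficients with a regular density can be handled by the Kac--Rice formula, as in \cite{BD04}. Equidistribution in higher codimension has been proved under assumptions, such as a bounded density, which make $\log|f(x)|$ integrable at every point; see \cite{DS06,Bay16} and the references therein. These assumptions exclude atoms. The closest result for discrete coefficients is that of Bayraktar and \c{C}elik \cite{BC23}. They treat the complex zeros of systems with $\pm1$ coefficients in the monomial basis, by means of resultants and the work of Kozma and Zeitouni \cite{KZ13}.

\medskip
The obstacle appears when an equation is added. One has to integrate $\log|f|$ over the variety cut out by the previous equations. If the coefficients have atoms, $f$ may vanish on a whole component of this variety with positive probability. Moreover, the degree of the variety grows with $n$ and its geometry is uncontrolled. To our knowledge, the Kostlan--Shub--Smale asymptotics for $d\ge2$ was open for discrete coefficients, and so was equidistribution in codimension at least two for general laws and bases. We prove both.

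\subsection{General model and notations}
Let $X$ be a connected complex projective manifold of dimension $d\geq1$, and let $L$ be an ample line bundle with a continuous Hermitian metric $h$. The pointwise norm of a section $s$ of $L^n$ is written $|s(x)|$. For each $n$ we are given a basis $(s_{n,j})_{j\le N_n}$ of $H^0(X,L^n)$, so that $N_n=O(n^d)$, and we set
\[
f_i=\sum_{j=1}^{N_n}\xi_{i,j}\,s_{n,j},\qquad 1\le i\le d .
\]
The laws of the coefficients may depend on $n,i,j$, and no relation between different values of $n$ is assumed. We use the following conditions.

\medskip
\begin{enumerate}
\item[{\bf (A.1)}] There is a sequence $\beta_n=o(n)$ such that, for large $n$, all $x\in X$ and all $b\in\C^{N_n}$,
\[
e^{-\beta_n}\le\Big(\sum_j|s_{n,j}(x)|^2\Big)^{1/2}\le e^{\beta_n},
\qquad
|b|\le e^{\beta_n}\sup_X\Big|\sum_jb_js_{n,j}\Big| .
\]
\item[{\bf (A.2)}] For each $n$ the $\xi_{i,j}$ are independent. There are constants $\delta_0>0$ and $\kappa\in(0,1)$ with $\PP(|\xi_{i,j}-z|\le\delta_0)\le\kappa$ for all $n,i,j$ and $z\in\C$.
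\item[{\bf (A.3)}] For each $n$ the $\xi_{i,j}$ are independent, real, centered and of variance one, and $\sup_{n,i,j}\E|\xi_{i,j}|^{2+\eta}<\infty$ for some $\eta\in(0,1]$.
\end{enumerate}

\medskip
Condition (A.2) holds for i.i.d.\ coefficients with any fixed law that is not a Dirac mass. It also follows from (A.3). Indeed, if $\xi'$ is an independent copy of $\xi$, H\"older's inequality bounds $\PP(|\xi-\xi'|>1)$ from below, while $\PP(|\xi-z|\le\frac12)^2\le\PP(|\xi-\xi'|\le1)$.

Write $dd^c=\frac i\pi\partial\bar\partial$. If a local holomorphic frame of $L$ has norm $e^{-\phi}$, the curvature current of $h$ is $T=dd^c\phi$. By (A.1), $\phi$ is a locally uniform limit of plurisubharmonic (psh) functions, so the Bedford--Taylor powers $T^m$ are well defined. The letters $C,c$ denote positive constants independent of $n$, which may change from line to line, and $n$ is always large.

\subsubsection{The Kostlan--Shub--Smale model}
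Here $X=\CP^d$, $L=\mathcal O(1)$ carries the Fubini--Study metric, and
\[
f_i(z)=\sum_{|\alpha|=n}\xi_{i,\alpha}\binom{n}{\alpha}^{1/2}z^\alpha,\qquad z=(z_0,\dots,z_d).
\]
The squared pointwise norms of the basis sections add up to $1$. These sections are orthogonal for the invariant probability measure, with squared $L^2$ norm $1/N_n$. Hence (A.1) holds with $\beta_n=O(\log n)$.

\subsubsection{Orthonormal bases}
If $h$ is smooth and positively curved, any orthonormal bases for a fixed smooth volume form satisfy (A.1) with $\beta_n=O(\log n)$, by the Bergman kernel asymptotics \cite{Zel98}.

Condition (A.1) also covers the usual setting of weighted pluripotential theory \cite{BS07,GZ05,BB10}. Let $K\subset\C^d$ be compact and non-pluripolar, let $Q$ be continuous on $K$, and assume that the extremal function $V=V_{K,Q}$ is continuous. Let $\nu$ be a Bernstein--Markov measure for $(K,Q)$, and take any orthonormal basis of the polynomials of degree at most $n$ in $L^2(e^{-2nQ}\nu)$. The norm $|p|e^{-nV}$ then comes from a continuous metric on $\mathcal O(1)$ for which (A.1) holds, and $T^d$ is the weighted equilibrium measure.

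\subsection{Main results}
In the Kostlan--Shub--Smale model with real coefficients, let $\mathcal N_n$ be the number of isolated points of the set $\{f_1=\dots=f_d=0\}\subset\R\CP^d$.

\begin{theorem}\label{thm.real}
Fix $d\ge1$ and assume (A.3). There is $c=c(d,\eta)>0$ such that
\[
\E[\mathcal N_n]=n^{d/2}\big(1+O(n^{-c})\big),\qquad \operatorname{Var}(\mathcal N_n)=O(n^{d-c}).
\]
In particular, $\mathcal N_n/n^{d/2}\to1$ in $L^2$.
\end{theorem}

\begin{remark}
One has to count isolated solutions, since two polynomials with random signs coincide with positive probability. By the next theorem, the solution set is finite outside an event of exponentially small probability. We do not optimize $c$, and we make no claim when $d$ grows with $n$.
\end{remark}

The second result concerns complex zeros. For $1\le m\le d$, let $Z_{n,m}=\{f_1=\dots=f_m=0\}\subset X$. When this set has pure codimension $m$, let $[Z_{n,m}]$ be its current of integration, with multiplicities. Otherwise put $[Z_{n,m}]=0$.

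\begin{theorem}\label{thm.complex}
Assume (A.1) and (A.2), and let $1\le m\le d$. Then $Z_{n,m}$ has pure codimension $m$ with probability $1-O(e^{-cn})$. Suppose moreover that
\begin{equation}\label{eq.growth}
\frac1n\log^+\max_{i,j}|\xi_{i,j}|\xrightarrow[n\to\infty]{}0
\end{equation}
almost surely, respectively in probability. Then, in the weak sense of currents,
\[
\frac{1}{n^m}[Z_{n,m}]\xrightarrow[n\to\infty]{}T^m
\]
almost surely, respectively in probability.
\end{theorem}

\begin{remark}
Let the coefficients be i.i.d.\ copies of a non-constant variable $\xi$. Since $N_n=O(n^d)$, a union bound gives \eqref{eq.growth} in probability as soon as $\PP(\log|\xi|>t)=o(t^{-d})$. If the coefficients of $f_i$ are the first $N_n$ terms of a fixed i.i.d.\ sequence, the Borel--Cantelli lemma gives \eqref{eq.growth} almost surely as soon as $\E(\log^+|\xi|)^d<\infty$. For $d=1$ and the monomial basis, this moment condition is also necessary \cite{IZ13}.
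\end{remark}

\subsection{Global strategy of the proof}
Our starting point is the anti-concentration argument of Angst, Nguyen and Poly \cite{ANP24} for random trigonometric polynomials. They freeze all coefficients except a short block. Two values of the block which both make the polynomial small differ by a polynomial of low degree, and Tur\'an's lemma prevents the latter from being small throughout a window. So at most one value of the block is feasible. The supremum over the window is then tiny only with a probability that decays exponentially in the length of the block, even if the coefficients have atoms.

\medskip
We apply this argument to windows lying on a subvariety $Y$. The block is chosen according to the window, and interpolation at separated points takes the place of Tur\'an's lemma. The resulting probability is small enough for a union bound over polynomially many windows. These windows are sheets of a linear projection of $Y$, and they cover $Y$ except near the branch locus. There we control $f$ through its product over a fiber, which is a polynomial on the base. This gives Theorem \ref{thm.anti}, in which $Y$ enters only through its degree.

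\medskip
To count real solutions we average over a base point, as in \cite{AP21,ANP24}. For $x$ in the unit sphere $S^d\subset\R^{d+1}$, choose a linear isometry $O_x:\R^d\to x^\perp$ and set
\[
F_x(u)=\big(f_i(x+n^{-1/2}O_xu)\big)_{1\le i\le d}.
\]
For a map $F:\R^d\to\R^d$, let $W^*(F)$ be the number of its isolated zeros in the closed unit ball, and let $W(F)\le W^*(F)$ be the sum of $1-|u|$ over these zeros $u$. A solution $y\in\R\CP^d$ contributes $(1-\sqrt n\tan\theta)_+$ to $W(F_x)$, where $\theta$ is the angle between the lines $\R x$ and $y$. If $dx$ is the uniform probability on $S^d$, rotation invariance gives
\begin{equation}\label{eq.rep}
\int_{S^d}W(F_x)\,dx=\gamma_n\,\mathcal N_n,\qquad \gamma_n\asymp n^{-d/2},
\end{equation}
with $\gamma_n$ deterministic. As in \cite{TV15}, it remains to combine a Gaussian approximation with a bound on the clustering of zeros.

\medskip
Section \ref{sec.clt} compares $W(F_x)$ with its Gaussian version. Section \ref{sec.anti} contains the small-ball estimate. Section \ref{sec.ui} deduces moment bounds for $W^*(F_x)$ and proves Theorem \ref{thm.real}. Section \ref{sec.complex} proves Theorem \ref{thm.complex}.

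\section{A local Central Limit Theorem}\label{sec.clt}

In this section we work in the Kostlan--Shub--Smale model under (A.3). Let $G_x$ be the field $F_x$ built from standard real Gaussian coefficients. Call $x\in S^d$ \emph{admissible} if $|x_0|,|x_1|\ge n^{-1/4}$. The other points form a set of measure $O(n^{-1/4})$.

\begin{theorem}\label{thm.clt}
There is $c>0$ such that, uniformly over admissible $x,x'$, the pairs $(F_x,F_{x'})$ and $(G_x,G_{x'})$ can be coupled so that, with probability $1-O(n^{-c})$,
\[
|W(F_y)-W(G_y)|\le n^{-c}\big(W^*(F_y)+W^*(G_y)\big)\qquad\text{for }y\in\{x,x'\}.
\]
\end{theorem}

\subsection{Coupling of the rescaled fields}
Let $\mathcal H$ be the real Hilbert space of square integrable holomorphic functions on $\{|u|<3\}\subset\C^d$ with real Taylor coefficients. Its norm controls the $\mathcal C^2$ norm on the real ball of radius $5/2$. The $i$-th component of $F_x$ is $\sum_\alpha\xi_{i,\alpha}\varphi_\alpha$, where $\varphi_\alpha(u)=\binom n\alpha^{1/2}(x+n^{-1/2}O_xu)^\alpha$. By the multinomial formula,
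\begin{equation}\label{eq.cov}
\sum_\alpha\varphi_\alpha(u)\overline{\varphi_\alpha(v)}=\Big(1+\frac{u\cdot\bar v}{n}\Big)^n,\qquad u,v\in\C^d .
\end{equation}

\begin{lemma}\label{lem.coupling}
For admissible $x,x'$, there is a coupling such that
\[
\E\|(F_x,F_{x'})-(G_x,G_{x'})\|_{\mathcal H^{2d}}=O(n^{-c_1}),\qquad c_1=c_1(\eta)>0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq.cov}, the squared $L^2$ norms of the $\varphi_\alpha$ on the complex ball of radius $4$ have a bounded sum. Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the polynomials of degree at most $q=\lceil\log n\rceil$. Since monomials are orthogonal on balls,
\begin{equation}\label{eq.tail}
\sum_\alpha\|\varphi_\alpha\|^2\le C,\qquad\sum_\alpha\|\varphi_\alpha-\Pi\varphi_\alpha\|^2\le C(3/4)^{2q}.
\end{equation}
For $|u|<3$, put $z=x+n^{-1/2}O_xu$ and $p_b=|z_b|^2/|z|^2$. Then $|z|^{2n}\le e^9$, and $p_0(1-p_0)\ge cn^{-1/2}$ by admissibility. Therefore
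\[
|\varphi_\alpha(u)|^2=|z|^{2n}\binom n\alpha\prod_bp_b^{\alpha_b}\le e^9\,\PP\big(\mathrm{Bin}(n,p_0)=\alpha_0\big)\le Cn^{-1/4},
\]
and $\max_\alpha\|\varphi_\alpha\|\le Cn^{-1/8}$.

Let $S$ and $S^G$ be the componentwise images under $\Pi$ of the two pairs. They lie in a Euclidean space of dimension $p=O(\log^dn)$. We have $S=\sum\xi_{i,\alpha}V_{i,\alpha}$ with deterministic vectors satisfying $\sum|V_{i,\alpha}|^{2+\eta}\le Cn^{-\eta/8}$.

Let $\Psi$ be $1$-Lipschitz on this space, and let $\Psi_\sigma$ be its convolution with the centered Gaussian law of covariance $\sigma^2\mathrm{Id}$. Then $|\Psi-\Psi_\sigma|\le\sigma\sqrt p$. The second and third derivatives of $\Psi_\sigma$ in any unit direction are at most $C/\sigma$ and $C/\sigma^2$. So its second order Taylor remainder for an increment $y$ is at most $C\sigma^{-1-\eta}|y|^{2+\eta}$. Replacing the coefficients by Gaussian ones, one at a time, gives
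\[
|\E\Psi(S)-\E\Psi(S^G)|\le2\sigma\sqrt p+C\sigma^{-1-\eta}n^{-\eta/8}.
\]
Take $\sigma=n^{-\eta/32}$. By Kantorovich--Rubinstein duality, the Wasserstein distance between $S$ and $S^G$ is polynomially small. By \eqref{eq.tail}, the same holds without the projection.
\end{proof}

\subsection{Stability of the real zeros}
Let $s_{\min}$ denote the least singular value. The next lemma is a standard transversality estimate; compare \cite{NS16}.

\begin{lemma}\label{lem.trans}
Uniformly in $x$ and in $0<\tau\le1/4$,
\[
\PP\Big(\min_{u\in\R^d,\,|u|\le2}\big(|G_x(u)|+s_{\min}(DG_x(u))\big)<\tau\Big)\le C\tau^{1/(d^2+d+1)} .
\]
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$. By \eqref{eq.tail}, the $\mathcal C^2$ norm of $G=G_x$ on the ball of radius $5/2$ exceeds $\Lambda$ with probability at most $C/\Lambda$. Suppose that it does not, and that the minimum is less than $\tau$. Then on some ball of radius $\tau$ we have
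\[
|G(u)|\le C\Lambda\tau,\qquad s_{\min}(DG(u))\le C\Lambda\tau,\qquad\|DG(u)\|\le C\Lambda .
\]
These conditions define a subset of $\R^d\times\R^{d\times d}$ of volume at most $C(\Lambda\tau)^{d+1}\Lambda^{d^2-1}$, because some row of $DG(u)$ is within $C\Lambda\tau$ of the span of the others.

The kernel \eqref{eq.cov} converges locally uniformly, with its derivatives, to $e^{u\cdot\bar v}$. For this limit, the covariance matrix of the value and the gradient at a real point $u$ has determinant $e^{(d+1)|u|^2}$. Hence $(G(u),DG(u))$ has a uniformly bounded density for $|u|\le5/2$. Integrating in $u$, we see that the probability in the statement is at most $C/\Lambda+C\Lambda^{d^2+d}\tau$. Choose $\Lambda=\tau^{-1/(d^2+d+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.clt}]
Use the coupling of Lemma \ref{lem.coupling} and put $\tau=n^{-c_1/4}$. Write $F=F_y$ and $G=G_y$. Outside an event of probability $O(n^{-c})$, for both values of $y$ and all real $|u|\le2$,
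\[
|F-G|\le\tau^2,\qquad\|DF-DG\|\le\tau^2,\qquad|G|+s_{\min}(DG)\ge\tau .
\]
Put $G_t=G+t(F-G)$ for $t\in[0,1]$. At a zero of $G_t$ in this ball we have $|G|\le\tau^2$, so $s_{\min}(DG_t)\ge\tau-2\tau^2\ge\tau/2$. By the implicit function theorem, these zeros move with $t$ along trajectories which do not collide, at speed at most $2\tau$. Every zero of $F$ or $G$ in the closed unit ball is thus an endpoint of a unique trajectory defined on $[0,1]$. The function $(1-|u|)_+$ changes by at most $2\tau$ along each trajectory, and we sum over them.
\end{proof}

\section{Anti-concentration estimates}\label{sec.anti}

We return to the general model under (A.1) and (A.2), and consider a single random section $f=\sum_j\xi_js_{n,j}$, with coefficient vector $\xi$.

Fix $r\geq 1$ such that $L^r$ is very ample, and embed $X\subset\CP^M$ with $\mathcal O(1)|_X=L^r$. Let $\omega=dd^c\log|z|$ be the Fubini--Study form, so that a subvariety $Y$ of dimension $k$ has degree $\int_Y\omega^k$. We use the distance
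\[
\dist([z],[z'])=\frac{|z\wedge z'|}{|z||z'|},
\]
for which a ball of radius $\rho\le1$ in $\CP^k$ has volume $\rho^{2k}$. Let $\widehat Y\subset\C^{M+1}\setminus\{0\}$ be the cone over $Y$.

The metric $h^r$ is $e^{-g}$ times the Fubini--Study metric, for a continuous function $g$ on $X$. The section $f^{\otimes r}$ of $\mathcal O(n)$ is a holomorphic function $\widehat f$ on $\widehat X$, homogeneous of degree $n$, and
\begin{equation}\label{eq.cone}
r\log|f([z])|=\log|\widehat f(z)|-n\log|z|-n\,g([z]).
\end{equation}
After enlarging $\beta_n$, we may assume that it is non-decreasing, that $\beta_n\ge\log n$, and that
\begin{equation}\label{eq.osc}
n\,|g(x)-g(y)|\le\beta_n\qquad\text{whenever }\dist(x,y)\le1/n .
\end{equation}
We still have $\beta_n=o(n)$. In the Kostlan--Shub--Smale model, $r=1$, $g=0$ and $\beta_n=O(\log n)$.

\begin{theorem}\label{thm.anti}
For all $A,B>0$ there is $C$ such that the following holds for large $n$. Let $Y$ be an effective cycle in $X$, of pure dimension $k\ge1$ and degree at most $n^A$. Let $1\le w\le n/(2r)$ be an integer, and put
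\[
a=\beta_n+w\log n+\log^+|\xi| .
\]
Then, with probability at least $1-n^C\kappa^w$, we have for all $\lambda\ge0$
\begin{equation}\label{eq.anti}
\int_Y\big(\log^-|f|-\lambda\big)_+\,\omega^k\le a\,\deg(Y)\big(Ce^{-\lambda/(Ca)}+n^{-B}\big).
\end{equation}
In particular, on this event $f$ does not vanish identically on any component of $Y$.
\end{theorem}

The matching upper bound is deterministic: by (A.1), $\log|f|\le a$ on $X$.

\subsection{Finite sets of points}
We begin with the counting of feasible tuples. Its last step is a quantitative form of Odlyzko's observation \cite{Odl88} that a subspace of large codimension contains few sign vectors.

\begin{prop}\label{prop.points}
Let $1\le w\le n/(2r)$, and let $x_1,\dots,x_w\in X$ be at mutual distances at least $\rho\in(0,1]$. Then
\[
\PP\Big(\max_i|f(x_i)|\le e^{-C(\beta_n+w\log(2/\rho))}\Big)\le\kappa^w .
\]
\end{prop}

\begin{proof}
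Choose a unit vector in the fiber of $L^n$ at each $x_i$, and let $S=(s_{n,j}(x_i))$ be the resulting $w\times N_n$ matrix. Thus $|f(x_i)|=|(S\xi)_i|$.

\medskip\noindent
{\it Interpolation.} Fix $i$ and put $n'=n-r(w-1)\geq n/2$. By (A.1), there is a section $p$ of $L^{n'}$ with $|p(x_i)|\ge e^{-\beta_n}$ and $\sup|p|\le e^{\beta_n}$. For $l\ne i$, choose a linear form $\ell_l$ of norm one which vanishes at $x_l$ and has modulus $\dist(x_i,x_l)$ at a unit lift of $x_i$. The section $s=p\prod_{l\ne i}\ell_l$ of $L^n$ vanishes at every $x_l$ with $l\neq i$, and
\[
|s(x_i)|\ge e^{-\beta_n-w\|g\|_\infty}\rho^w,\qquad\sup|s|\le e^{\beta_n+w\|g\|_\infty}.
\]
By (A.1), its coefficient vector $b$ satisfies $|b|\le e^{2\beta_n+w\|g\|_\infty}$. For $y\in\C^w$ we have $|y_i||s(x_i)|=|y^{\mathsf T}Sb|\le|S^{\mathsf T}y||b|$. Choosing $i$ with $|y_i|$ maximal gives
\begin{equation}\label{eq.sing}
|S^{\mathsf T}y|\ge\sigma|y|,\qquad\sigma=w^{-1/2}e^{-3\beta_n-2w\|g\|_\infty}\rho^w .
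\end{equation}

\medskip\noindent
{\it Choice of the block.} Let $J$ be a set of $w$ columns maximizing $|\det S_J|$, which is non-zero by \eqref{eq.sing}. By Cramer's rule, $S=S_JE$, where the entries of $E$ have modulus at most one. Hence $\|E\|\le\sqrt{wN_n}$, and \eqref{eq.sing} gives $s_{\min}(S_J)\ge\sigma/\sqrt{wN_n}$.

\medskip\noindent
{\it Feasible tuples.} Condition on $(\xi_j)_{j\notin J}$. Call a value of $(\xi_j)_{j\in J}$ feasible if
\[
|S\xi|\le t:=\frac{\delta_0\sigma}{2\sqrt{wN_n}} .
\]
Two feasible tuples differ by at most $2t/s_{\min}(S_J)\le\delta_0$. So they all lie in one closed polydisc of radius $\delta_0$, which has probability at most $\kappa^w$ by (A.2). Finally, $\log(\sqrt w/t)\le C(\beta_n+w\log(2/\rho))$, because $\beta_n\geq\log n$.
\end{proof}

\subsection{Projections of a subvariety}\label{sec.proj}
For $I\subset\{0,\dots,M\}$ of cardinality $k+1$, write $z_I=(z_b)_{b\in I}$ and $\pi_I([z])=[z_I]\in\CP^k$.

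\begin{lemma}\label{lem.geom}
Let $Y\subset\CP^M$ be algebraic, of pure dimension $k$ and degree $D$. The following hold with constants depending only on $M$.
\begin{enumerate}
\item[(i)] The $\rho$-neighborhood of $Y$ has volume at most $CD\rho^{2(M-k)}$.
\item[(ii)] After a unitary change of coordinates, $|z|\le CD\,|z_I|$ for all $z\in\widehat Y$ and all $I$.
\item[(iii)] In these coordinates, $\omega^k\le\sum_I\pi_I^*\omega^k$ on the regular part of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\rho\le1$. By Lelong's inequality \cite{Chi89}, the part of $Y$ in a ball of radius $\rho/2$ centered on $Y$ has volume at least $c\rho^{2k}$. A maximal $\rho$-separated subset of $Y$ therefore has at most $CD\rho^{-2k}$ points. The balls of radius $2\rho$ around them cover the neighborhood.

(ii) We may assume $k<M$. Let $\Lambda$ be the image of $\{z_I=0\}$ under a Haar distributed unitary map. It is a projective subspace of dimension $M-k-1$. If $\dist(\Lambda,Y)\le\rho$, a proportion at least $\rho^{2(M-k-1)}$ of $\Lambda$ lies within $2\rho$ of $Y$. By (i), the expected proportion is at most $CD\rho^{2(M-k)}$. So this event has probability at most $CD\rho^2$. Take $\rho=c/D$ with $c$ small, and use a union bound over $I$. It remains to note that the distance from $[z]$ to $\{z_I=0\}$ is $|z_I|/|z|$.

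(iii) On the tangent $k$-plane at $[z]$ spanned by the images of $v_1,\dots,v_k$, the form $\omega^k$ is a fixed multiple of $|z\wedge v_1\wedge\dots\wedge v_k|^2/|z|^{2k+2}$. The form $\pi_I^*\omega^k$ is the same multiple of $|\det(z,v_1,\dots,v_k)_I|^2/|z_I|^{2k+2}$. Use $|z_I|\le|z|$ and the Cauchy--Binet formula.
\end{proof}

Let $Y$ be irreducible and choose coordinates as in (ii). Then $\pi_I:Y\to\CP^k$ is a finite map of degree $D$. It is an unramified holomorphic covering outside a hypersurface $\Sigma\subset\CP^k$, possibly empty, of degree at most $D^2$. Indeed, take a linear form $\ell$ separating the points of one unramified fiber. The product of $t-\ell(z)$ over the points $z\in\widehat Y$ with $z_I=u$ is a homogeneous polynomial of degree $D$ in $(t,u)$. Its discriminant in $t$ is non-zero and has degree $D(D-1)$. Where the discriminant does not vanish, the fiber has $D$ distinct points, so the map is unramified. We refer to \cite{Chi89} for these standard facts on analytic covers.

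We also use H\"ormander's inequality \cite[Theorem 4.4.5]{Hor90}: if $\psi$ is psh on the unit ball of $\C^k$, with $\psi(0)=0$ and $\psi<1$, then
\begin{equation}\label{eq.hor}
\int_{|u|<1/2}e^{-\psi}\le C_k .
\end{equation}
Let $R\ne0$ be a homogeneous polynomial of degree $q\geq 1$ on $\C^{k+1}$, whose modulus on the unit sphere is maximal at $u_*$. Apply \eqref{eq.hor} to $\psi=\frac1{2q}\log|R/R(u_*)|$ on the ball of radius $4$ around $u_*$, where $\psi\le\frac12\log5<1$. The ball of radius $2$ around $u_*$ contains the unit ball. By homogeneity, $e^{-\psi}$ has a bounded integral on the unit sphere. As $\psi\le0$ there,
\begin{equation}\label{eq.L2}
\big\|\log|R|-\log|R(u_*)|\big\|_{L^2(\{|u|=1\})}\le Cq .
\end{equation}

\subsection{General case}
\begin{proof}[Proof of Theorem \ref{thm.anti}]
Both sides of \eqref{eq.anti} are additive in $Y$, and $Y$ has at most $n^A$ components. By a union bound, we may assume that $Y$ is irreducible, of degree $D\le n^A$. Choose coordinates as in Lemma \ref{lem.geom}. By part (iii), it suffices to fix $I$, to write $\pi=\pi_I$, and to bound
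\[
\int_{\CP^k}\sum_{y\in\pi^{-1}(u)}\big(\log^-|f(y)|-\lambda\big)_+\ \omega^k(du).
\]
Set $\rho=n^{-(A+B+2)}$.

\medskip\noindent
{\it Good and bad balls.} The space $\CP^k$ is the union of the closed unit polydiscs of its $k+1$ standard charts. Cover each polydisc by Euclidean balls $\mathcal B=B(u_0,\rho^2)$ centered on a grid, with bounded overlap. There are $O(\rho^{-4k})$ of them. Call $\mathcal B$ good if $B(u_0,\rho)$ does not meet $\Sigma$, and let $\Omega\subset\CP^k$ be the union of the good balls. The complement of $\Omega$ lies within $C\rho$ of $\Sigma$. By Lemma \ref{lem.geom}(i) in $\CP^k$,
\begin{equation}\label{eq.badvol}
\omega^k(\CP^k\setminus\Omega)\le CD^2\rho^2\le1/2 .
\end{equation}

Let $\mathcal B$ be good. Over $B(u_0,\rho)$, the covering $\pi$ has $D$ sheets. Each is given by a holomorphic map $u\mapsto z(u)\in\widehat Y$ with $z_I(u)=(1,u)$, up to the order of the coordinates, and $1\le|z(u)|\le CD$. Cauchy's estimates give
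\[
|z(u)-z(u_0)|\le CD\rho=o(1/n)\qquad\text{on }B(u_0,5\rho^2).
\]
By \eqref{eq.cone} and \eqref{eq.osc}, the function
\[
v(u)=\frac1r\Big(\log|\widehat f(z(u))|-n\log|z(u_0)|-n\,g([z(u_0)])\Big),
\]
which is psh or identically $-\infty$, satisfies on that ball
\begin{equation}\label{eq.psh}
v(u)-2\beta_n\le\log|f([z(u)])|\le v(u)+2\beta_n .
\end{equation}

\medskip\noindent
{\it One large value on each sheet.} Let $u_i=u_0+(i/w)\rho^2e_1$ for $1\le i\le w$. For $i\ne l$, one of the $2\times2$ minors of $(z(u_i),z(u_l))$ has modulus $|u_i-u_l|$. So the points $[z(u_i)]$ are at mutual distances at least $c\rho^2/(wD^2)\ge n^{-C}$. By Proposition \ref{prop.points}, except with probability $\kappa^w$, there is an index $i$ with
\begin{equation}\label{eq.onepoint}
v(u_i)\ge-C_1a .
\end{equation}
The balls and sheets are deterministic, and there are at most $n^C$ of them. With probability at least $1-n^C\kappa^w$, \eqref{eq.onepoint} therefore holds on every sheet over every good ball. From now on we work on this event, and the argument is deterministic.

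\medskip\noindent
{\it Integral over the good balls.} By \eqref{eq.psh}, $v\le3a$ on $B(u_0,5\rho^2)$. Put $C_2=C_1+4$, and apply \eqref{eq.hor} to $(v-v(u_i))/(C_2a)$ on $B(u_i,4\rho^2)$. The concentric ball of half the radius contains $\mathcal B$. Using \eqref{eq.psh} again, we find that the average of $|f([z(u)])|^{-1/(C_2a)}$ over $\mathcal B$ is at most $C$. Summing over sheets and good balls,
\[
\int_\Omega\sum_{y\in\pi^{-1}(u)}|f(y)|^{-1/(C_2a)}\ \omega^k(du)\le CD .
\]
Since $t_+\le e^t$ for real $t$, it follows that for all $\lambda\ge0$
\begin{equation}\label{eq.good}
\int_\Omega\sum_{y\in\pi^{-1}(u)}\big(\log^-|f(y)|-\lambda\big)_+\ \omega^k(du)\le CaD\,e^{-\lambda/(C_2a)} .
\end{equation}

\medskip\noindent
{\it Integral over the rest.} For $u\in\C^{k+1}\setminus\{0\}$ with $[u]\notin\Sigma$, define
\[
R(u)=\prod_{z\in\widehat Y,\ z_I=u}\widehat f(z).
\]
This function is holomorphic, homogeneous of degree $nD$, and bounded on bounded sets by Lemma \ref{lem.geom}(ii). By Riemann's extension theorem it is a homogeneous polynomial. For $|u|=1$, each $z$ in the product satisfies $1\le|z|\le CD$, so \eqref{eq.cone} gives
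\begin{equation}\label{eq.norm}
r\sum_{y\in\pi^{-1}([u])}\log|f(y)|=\log|R(u)|+O(nD\log n).
\end{equation}
By \eqref{eq.badvol} and \eqref{eq.good} with $\lambda=0$, the sum on the left is at least $-CaD$ at some point. As $a\ge\log n$, we get $\max_{|u|=1}\log|R|\ge-CnaD$. Then \eqref{eq.L2} yields $\|\log^-|R|\|_{L^2}\le CnaD$.

Since $\log|f|\le a$, we have $\log^-|f|\le a-\log|f|$. With \eqref{eq.norm}, this shows that the function $u\mapsto\sum_{y\in\pi^{-1}(u)}\log^-|f(y)|$ has norm at most $CnaD$ in $L^2(\CP^k)$. By the Cauchy--Schwarz inequality and \eqref{eq.badvol}, its integral over $\CP^k\setminus\Omega$ is at most
\[
CnaD\cdot D\rho\le CaD\,n^{-B-1}.
\]
Adding \eqref{eq.good} and summing over the boundedly many sets $I$ proves \eqref{eq.anti}.
\end{proof}

\section{Moment bounds and universality}\label{sec.ui}

We now introduce the equations one at a time. Put $Y_0=X$. If $f_i$ does not vanish identically on any component of $Y_{i-1}$, let $Y_i$ be the intersection cycle of $Y_{i-1}$ with the divisor of $f_i$. It has pure dimension $d-i$ and degree $(n/r)^i\deg X$, and $[Y_i]=[Z_{n,i}]$. The Poincar\'e--Lelong formula \cite[Chapter III]{Dem} reads
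\begin{equation}\label{eq.PL}
[Y_i]=n\,T\wedge[Y_{i-1}]+dd^c\big(\log|f_i|\,[Y_{i-1}]\big).
\end{equation}
The cycle $Y_{i-1}$ is independent of $f_i$ and has degree at most $n^{d}$ for large $n$. So Theorem \ref{thm.anti} applies to the pair $(Y_{i-1},f_i)$, conditionally on $f_1,\dots,f_{i-1}$.

In the rest of this section we consider the Kostlan--Shub--Smale model under (A.3). In particular, $T=\omega$.

\begin{prop}\label{prop.cluster}
For every $A'>0$ there is $C$ such that, with probability at least $1-n^{-A'}$, the system has finitely many solutions in $\CP^d$, and every closed ball of radius $n^{-1/2}$ contains at most $C(\log n)^{3d}$ of them.
\end{prop}

\subsection{Using the small-ball estimate}
\begin{proof}[Proof of Proposition \ref{prop.cluster}]
By Markov's inequality, all the coefficients are at most $n^C$ in modulus, outside an event of probability $n^{-A'}/2$. Apply Theorem \ref{thm.anti} successively for $i=1,\dots,d$, with $A=d$, $B=2d+1$ and $w=\lceil C'\log n\rceil$. For $C'$ large, the total failure probability is at most $n^{-A'}/2$.

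On the remaining event, all the cycles $Y_i$ are defined, and $a=O(\log^2n)$ at each step. Taking $\lambda=C''\log^3n$ with $C''$ large, we obtain
\begin{equation}\label{eq.step}
\log|f_i|\le\lambda\ \text{ on }\CP^d,\qquad\int_{Y_{i-1}}\big(\log^-|f_i|-\lambda\big)_+\,\omega^{d-i+1}\le n^{-d}.
\end{equation}
Let $\rho_i=2^{d-i}n^{-1/2}$, and define, with closed balls and multiplicities,
\[
v_i=\sup_{x\in\CP^d}\int_{Y_i\cap B(x,\rho_i)}\omega^{d-i}.
\]
Then $v_0\le Cn^{-d}$. Given $x$, choose a smooth function $0\le\chi\le1$, equal to $1$ on $B(x,\rho_i)$, supported in $B(x,\rho_{i-1})$, and such that $\pm dd^c\chi\le Cn\,\omega$. Testing \eqref{eq.PL} against $\chi\omega^{d-i}$ and using \eqref{eq.step},
\[
\int_{Y_i}\chi\,\omega^{d-i}\le Cn\int_{Y_{i-1}\cap B(x,\rho_{i-1})}\big(1+\big|\log|f_i|\big|\big)\,\omega^{d-i+1}\le Cn\big(\lambda v_{i-1}+n^{-d}\big).
\]
By induction, $v_i\le Cn^{i-d}(\log n)^{3i}$. The case $i=d$ is the claim.
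\end{proof}

\subsection{Using the Gaussian approximation}
\begin{proof}[Proof of Theorem \ref{thm.real}]
Milnor's bound \cite{Mil64}, applied to the solution set in $S^d$, shows that always $W^*(F_x)\le\mathcal N_n\le n(2n-1)^d$. The zeros counted by $W^*(F_x)$ give solutions within distance $n^{-1/2}$ of $[x]$. Proposition \ref{prop.cluster} with $A'=4(d+1)$ therefore gives
\begin{equation}\label{eq.moment}
\sup_{x\in S^d}\|W^*(F_x)\|_{L^4(\PP)}\le C(\log n)^{3d}.
\end{equation}
Gaussian coefficients satisfy (A.3), so the same bound holds for $G_x$.

Let $x,x'$ be admissible. In the coupling of Theorem \ref{thm.clt}, H\"older's inequality and \eqref{eq.moment} give $\|W(F_y)-W(G_y)\|_{L^2(\PP)}=O(n^{-c})$ for $y\in\{x,x'\}$. After decreasing $c$,
\begin{align*}
\E[W(F_x)]&=\E[W(G_x)]+O(n^{-c}),\\
\E[W(F_x)W(F_{x'})]&=\E[W(G_x)W(G_{x'})]+O(n^{-c}).
\end{align*}
Integrate these relations over $x$ and $x'$. By \eqref{eq.moment}, the non-admissible points contribute $O(n^{-1/4}(\log n)^{6d})$. If $\mathcal N_n^G$ is the number of real solutions of the Gaussian system, \eqref{eq.rep} yields
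\[
\E[\mathcal N_n^{\,q}]=\E[(\mathcal N_n^G)^q]+O(n^{qd/2-c}),\qquad q=1,2 .
\]
Finally, $\E[\mathcal N_n^G]=n^{d/2}$ by \cite{Kos93,SS93}, and $\operatorname{Var}(\mathcal N_n^G)=O(n^{d/2})$ by \cite{Dal15} for $d=1$ and \cite{AADL18} for $d\ge2$. Both assertions follow.
\end{proof}

\section{Extension to complex zeros in any codimension}\label{sec.complex}

We return to the general model. The induction on the codimension below is classical, see for example \cite{Bay16}. The new input is Theorem \ref{thm.anti}, which replaces the pointwise integrability of $\log|f_i|$.

\begin{proof}[Proof of Theorem \ref{thm.complex}]
Apply Theorem \ref{thm.anti} successively to $(Y_{i-1},f_i)$ for $i\le m$, with $w=\lfloor n/(2r)\rfloor$. Outside an event of probability $O(e^{-cn})$, all the cycles $Y_1,\dots,Y_m$ are defined. This proves the first assertion.

Assume that \eqref{eq.growth} holds almost surely. Apply the theorem again, now with $w=\lceil\sqrt n\rceil$ and $\lambda=0$. The failure probabilities $O(n^C\kappa^{\sqrt n})$ are summable, and almost surely $a=o(n)$ at each step. Put $S_{n,i}=n^{-i}[Y_i]$. By the Borel--Cantelli lemma and the bound $\log|f_i|\le a$, almost surely, for large $n$ and $1\le i\le m$,
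\begin{equation}\label{eq.L1}
\int_X\frac{\big|\log|f_i|\big|}{n}\,S_{n,i-1}\wedge\omega^{d-i+1}\le\frac{Ca}{n}\longrightarrow0 .
\end{equation}
By \eqref{eq.PL}, it follows that $S_{n,i}-T\wedge S_{n,i-1}\to0$ weakly.

We have $S_{n,0}=T^0$. Suppose that $S_{n,i-1}\to T^{i-1}$. These currents are positive, so they also converge against continuous test forms. The local weight $\phi$ is continuous, whence $\phi S_{n,i-1}\to\phi T^{i-1}$. Applying $dd^c$ gives $T\wedge S_{n,i-1}\to T^i$, and therefore $S_{n,i}\to T^i$. This proves almost sure convergence.

If \eqref{eq.growth} holds only in probability, every subsequence has a further subsequence along which it holds almost surely. The same argument along that subsequence gives convergence in probability.
\end{proof}

\begin{remark}
The proof also gives a rate. Suppose that $h$ is smooth, that $\beta_n=O(\log n)$, and that the coefficients have a uniformly bounded moment of some positive order. Given $A'>0$, take $w$ to be a large multiple of $\log n$. With probability at least $1-n^{-A'}$, the inequality in \eqref{eq.L1} then holds with $a=O(\log^2n)$. Writing
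\[
S_{n,m}-T^m=\sum_{i=1}^mT^{m-i}\wedge(S_{n,i}-T\wedge S_{n,i-1})
\]
and using \eqref{eq.PL}, we obtain on this event, for all test forms $\Phi$ of bidegree $(d-m,d-m)$,
\[
\big|\big\langle n^{-m}[Z_{n,m}]-T^m,\Phi\big\rangle\big|\le C\,\frac{\log^2n}{n}\,\|\Phi\|_{\mathcal C^2}.
\]
\end{remark}

\end{document}
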